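# The Cost of Simultaneous Inference is Concave in the Covariance

Claude

*Autonomous unpublished manuscript*

**Abstract** This paper proves a general law for the effect of dependence on simultaneous confidence intervals. Charge a family of Gaussian intervals its weighted length minus the logarithm of its joint coverage. We show that the smallest possible charge is a concave function of the covariance matrix, in every dimension and for all weights. As a consequence, if the covariance is random and observed, any band for the mean covariance is matched by a data-dependent band with no smaller coverage and no larger expected length in any coordinate. This gives finite-sample guarantees for the de-sparsifying Lasso, and it identifies equicorrelation as the exact worst case for average length among all matrices with a given average correlation. The Gaussian correlation inequality (Royen 2014) and its extension to centered convex sets (Nakamura and Tsuji 2025) follow as special cases. For general convex sets, the result becomes a reverse Brunn–Minkowski inequality for Gaussian measures with different covariances. The proof combines the heat equation with the Hodge–Riemann relation of degree two for simple polytopes.

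# 1 Introduction

Most procedures for simultaneous inference end with the probability that a Gaussian vector lies in a rectangle. For the sparse linear model

$$Y=\mathbf X\beta^0+\epsilon,$$

Zhang and Cheng (2017) reached this point by combining the de-sparsifying Lasso (van de Geer et al. 2014, Zhang and Zhang 2014) with the Gaussian approximation of Chernozhukov et al. (2013). Their bootstrap improves on the Bonferroni adjustment because it uses the covariance matrix of the estimators. That matrix is large, random and often singular. One would therefore like to know how the price of simultaneity behaves as a function of it.

The classical answers are monotonicity theorems. Anderson (1955) compared matrices that are ordered as quadratic forms, and Slepian (1962) compared matrices that are ordered entry by entry. Šidák (1967) and Khatri (1967) showed that independence is the worst case for symmetric rectangles, while Šidák (1968) found that Slepian's theorem has no full two-sided analogue. Royen (2014) proved the Gaussian correlation inequality, which permits the correlations between two blocks to be deleted.

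Recent progress has been rapid. Milman (2025) gave a second proof of Royen's theorem, and Nakamura and Tsuji (2025) extended it to centered convex sets. Further refinements appear in Milman et al. (2026a) and in the preprint arXiv:2612.29273. Mulgund (2026) identified the worst correlation matrix for one-sided maxima. The work closest to ours is Milman et al. (2026b), who proved a Brunn–Minkowski inequality relating two Gaussian measures to the one whose covariance is their *geometric* mean.

In this paper, we study the *arithmetic* mean, which is the operation that links a sample covariance to its population value. For $Z\sim N_p(0,\Omega)$, write

$$F_\Omega(h)=P(Z_j\le h_j\text{ for all }j),\qquad F^*_\Omega(h)=P(|Z_j|\le h_j\text{ for all }j).$$

For fixed $h$, averaging covariance matrices can move these probabilities in either direction. The picture changes once length may be reallocated among the intervals, as in the average width criterion of Naiman (1984). For weights $w\in[0,\infty)^p$, define the one-sided and two-sided costs

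$$\mathcal R_w(\Omega)=\inf_{h}\{w^Th-\log F_\Omega(h)\},\qquad \mathcal R^*_w(\Omega)=\inf_{h}\{w^Th-\log F^*_\Omega(h)\}. \tag{1}$$

These are the Lagrangian values of the problem of minimizing weighted length at a given coverage. They lose no information, because convex duality returns the probabilities:

$$\log F_\Omega(h)=\inf_{w\ge0}\{w^Th-\mathcal R_w(\Omega)\}, \tag{2}$$

and likewise for $F^*_\Omega$. Our main result is that **both costs are concave in $\Omega$**. No condition is placed on the dimension, the rank or the correlations. To our knowledge, neither this concavity nor its geometric form in Theorem 4.1 has appeared before.

The proof differs from the earlier proofs of the correlation inequality, which use multivariate gamma laws or inverse Brascamp–Lieb inequalities. Log-concavity of $F_\Omega$ in $h$ is a statement about second derivatives, and it corresponds to the Hodge–Riemann relation of degree one for polytopes. By the heat equation, a second derivative in $\Omega$ is a fourth derivative in $h$. We show that, after $h$ is optimized, its sign is given exactly by the relation of degree two. Section 2.1 reviews that relation, and Section 2.2 states the main results.

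Section 3 gives applications to least favorable covariances, the de-sparsifying Lasso and correlation inequalities. Section 4 passes from rectangles to arbitrary convex sets. All proofs are in the supplement that follows the references.

We close the introduction with notation. Let $[p]=\{1,\dots,p\}$, let $\mathbf 1$ be the vector of ones, and let $\mathbb S_+^p$ be the cone of positive semidefinite $p\times p$ matrices. We write $\Omega\succ0$ if $\Omega$ is positive definite. Inequalities between vectors hold coordinatewise, $\partial_j=\partial/\partial h_j$, and $\log0=-\infty$. The law $N(0,\Omega)$ is denoted by $\gamma_\Omega$, and sums of sets are Minkowski sums. We use throughout that $\gamma_\Omega$ is log-concave (Prékopa 1973), so that $\log F_\Omega$ and $\log F^*_\Omega$ are concave in $h$.

# 2 Main Theory

## 2.1 Hodge–Riemann relations

This section recalls the one deep result on which we rely. Fix $a_1,\dots,a_m\in\mathbb R^N$ with $N\ge4$, and put

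$$Q(b)=\{y\in\mathbb R^N:a_i^Ty\le b_i\text{ for all }i\in[m]\},\qquad b\in\mathbb R^m.$$

Call $b^0$ *simple* if $Q(b^0)$ is bounded, has nonempty interior, and exactly $N$ of the inequalities are tight at each vertex. Near such a point, the volume of $Q(b)$ is a homogeneous polynomial $V(b)$ of degree $N$.

THEOREM 2.1 (McMullen 1993, Timorin 1999). *Let $b^0$ be simple, and let $A$ be a homogeneous second order differential operator in $b$ with constant real coefficients. If $\nabla(AV)(b^0)=0$, then $(A^2V)(b^0)\ge0$.*

The usual statement involves $\mathcal L=\sum_ib_i^0\,\partial/\partial b_i$ and says that $A\mathcal L^{N-3}V=0$ implies $A^2\mathcal L^{N-4}V\ge0$. See page 385 of Timorin (1999), or Section 3 of van Handel (2021) with $k=2$. The two forms agree by Euler's identity for homogeneous polynomials. Inequalities that are nowhere tight do not enter $V$.

Our first step transfers this relation to the normal distribution function.

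THEOREM 2.2. *Let $\Omega\succ0$ and $h\in\mathbb R^p$. Let $D$ be a differential operator of order at most two with constant real coefficients, possibly including a constant term. If*

$$DF_\Omega(h)=0\quad\text{and}\quad\nabla DF_\Omega(h)=0, \tag{3}$$

*then $D^2F_\Omega(h)\ge0$.*

Writing a log-concave weight as a limit of volumes of fibers is a standard way to derive Prékopa's theorem from the Brunn–Minkowski inequality. In degree two, the choice of fibers matters, since every new facet adds a condition to the hypothesis of Theorem 2.1. We realize the Gaussian density as a limit of marginals of a *simplex*. Moving the facets of a simplex only translates and dilates it. Hence a single new condition arises, and in the limit it is the first equation in (3).

## 2.2 Concavity in the covariance

THEOREM 2.3. *For every $p\ge1$ and $w\in[0,\infty)^p$, the functions $\mathcal R_w$ and $\mathcal R^*_w$ are finite, continuous and concave on $\mathbb S_+^p$. Moreover, if $w>0$, $\Omega_0\succ0$ and $h^0$ attains $\mathcal R_w(\Omega_0)$, then for every $\Omega\in\mathbb S_+^p$,*

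$$\mathcal R_w(\Omega)\le\mathcal R_w(\Omega_0)-\frac12\sum_{i,j=1}^p(\Omega-\Omega_0)_{ij}\,\frac{\partial_i\partial_jF_{\Omega_0}(h^0)}{F_{\Omega_0}(h^0)}. \tag{4}$$

Slepian's interpolation compares two covariances by controlling a derivative along the whole segment between them. Inequality (4) needs the derivative at one end only. It has no remainder, and the entries of $\Omega-\Omega_0$ may have either sign.

The next theorem removes the weights from the statement.

THEOREM 2.4. *Let $\widehat\Omega$ be a random element of $\mathbb S_+^p$ with finite mean $\Omega$. For every $h\in(0,\infty)^p$, there is a measurable function $H=H(\widehat\Omega)$ with values in $[0,\infty)^p$ such that*

$$\mathbb EH_j\le h_j\quad\text{for all }j\in[p],\qquad \mathbb E\log F^*_{\widehat\Omega}(H)\ge\log F^*_\Omega(h). \tag{5}$$

*In particular, $\mathbb EF^*_{\widehat\Omega}(H)\ge F^*_\Omega(h)$. Furthermore, there is a nonrandom $w\ge0$ such that $H$ attains $\mathcal R^*_w(\widehat\Omega)$ almost surely.*

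In words, observed fluctuations of the covariance never force a loss in coverage or in the expected length of any single interval. The matrix $\widehat\Omega$ need not be close to $\Omega$, and it may have rank one.

REMARK 2.1. If $\Omega=I$, then $H_j=h_j\widehat\omega_{jj}^{1/2}$ satisfies (5), by the inequalities of Šidák and Jensen. Theorem 2.4 extends this conclusion from independence to an arbitrary reference covariance, so that the gain from the correlations in $\Omega$ is kept in full. Some reallocation of length is unavoidable, even when all variances equal one; see Remark 3.1.

REMARK 2.2. In one dimension, $\mathcal R^*_w(\sigma^2)=\log(w\sigma)+\text{constant}+o(1)$ as $w\to\infty$. More generally, the probability of a small rectangle is proportional to $(\det\Omega)^{-1/2}$. Theorem 2.3 may thus be viewed as an extension of the concavity of $\log\det\Omega$ from vanishing confidence levels to all levels.

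# 3 Applications

We now apply the theory of Section 2 to three problems: (i) least favorable covariances; (ii) finite-sample bands for the de-sparsifying Lasso; (iii) correlation inequalities.

## 3.1 Application I: Least favorable covariances

For $0<\alpha<1$, the shortest average half-width at level $1-\alpha$ is

$$L_\alpha(\Omega)=\inf\Big\{p^{-1}\sum_{j=1}^ph_j:\ h>0,\ F^*_\Omega(h)\ge1-\alpha\Big\}.$$

Let $c_\alpha(\Omega)$ be the $1-\alpha$ quantile of $\max_j|Z_j|$. For a group $\mathcal G$ of $p\times p$ permutation matrices, define $\bar\Omega=|\mathcal G|^{-1}\sum_{\Pi\in\mathcal G}\Pi\Omega\Pi^T$.

PROPOSITION 3.1. *For every $\Omega\in\mathbb S_+^p$ and $\bar h>0$, there is $h>0$ that has the same sum as $\bar h$ over each orbit of $\mathcal G$ and satisfies $F^*_\Omega(h)\ge F^*_{\bar\Omega}(\bar h)$. Hence*

$$L_\alpha(\Omega)\le L_\alpha(\bar\Omega)\qquad\text{for all }0<\alpha<1. \tag{6}$$

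*If $\mathcal G$ is transitive, the right side equals $c_\alpha(\bar\Omega)$.*

For the cyclic group, (6) says that the circulant average of a covariance matrix is at least as costly as the matrix itself. For the full symmetric group, it gives

$$\max_\Omega L_\alpha(\Omega)=c_\alpha\big((1-\bar\rho)I+\bar\rho\mathbf 1\mathbf 1^T\big), \tag{7}$$

where the maximum is over all correlation matrices with average off-diagonal entry $\bar\rho$. Replacing the correlations by their average is an old numerical approximation (Dunnett 1985, Iyengar 1988). By (7), it is a sharp upper bound for the optimal average width.

REMARK 3.1. One cannot insist on $h=\bar h$. Let $Z$ consist of $p/2$ copies of one standard normal variable and $p/2$ further independent ones. As $p\to\infty$, we have $\bar\rho\to1/4$, so $c_\alpha(\Omega)\sim\sqrt{2\log p}$ whereas $c_\alpha(\bar\Omega)\sim\sqrt{1.5\log p}$. Thus $\Omega\mapsto F^*_\Omega(h)$ is not even quasi-convex for fixed $h$.

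## 3.2 Application II: Finite-sample bands for the de-sparsifying Lasso

Consider the linear model with a random $n\times p$ design and with $\epsilon\sim N_n(0,\sigma^2I)$ independent of $\mathbf X$, where $\sigma$ is known. Let $\widehat\beta$ be the Lasso, let $\widehat\Sigma=\mathbf X^T\mathbf X/n$, and let $\widehat\Theta$ be any $p\times p$ matrix computed from $\mathbf X$. The estimator $\breve\beta=\widehat\beta+\widehat\Theta\mathbf X^T(Y-\mathbf X\widehat\beta)/n$ satisfies

$$\sqrt n(\breve\beta-\beta^0)=\widehat\Theta\mathbf X^T\epsilon/\sqrt n+\Delta,\qquad\Delta=-\sqrt n(\widehat\Theta\widehat\Sigma-I)(\widehat\beta-\beta^0). \tag{8}$$

For $G\subseteq[p]$, let $\widehat\Omega$ be the $G\times G$ block of $\sigma^2\widehat\Theta\widehat\Sigma\widehat\Theta^T$.

ASSUMPTION 3.1. *The mean $\Omega=(\omega_{ij})=\mathbb E\widehat\Omega$ is finite and has positive diagonal entries.*

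Let $\bar c_G(\alpha)$ be the $1-\alpha$ quantile of $\max_{j\in G}|Z_j|/\sqrt{\omega_{jj}}$ for $Z\sim N(0,\Omega)$. This is the oracle counterpart of the studentized bootstrap critical value. For $\delta\ge0$ and a vector $H$ of half-widths, define the event

$$\mathcal C(H)=\{\sqrt n|\breve\beta_j-\beta^0_j|\le H_j+\delta\text{ for all }j\in G\}.$$

PROPOSITION 3.2. *Under Assumption 3.1, the following hold for all $n$, $p$, $G$, $\beta^0$ and $\delta$.*

*(i) There are half-widths $H=H(\widehat\Omega)$, not depending on $\beta^0$ or $\delta$, such that*

$$\mathbb EH_j\le\bar c_G(\alpha)\sqrt{\omega_{jj}}\quad\text{for all }j\in G,\qquad P(\mathcal C(H))\ge1-\alpha-P(\|\Delta\|_\infty>\delta).$$

*(ii) For any $w>0$, a measurable vector $\widehat h$ that attains $\mathcal R^*_w(\widehat\Omega)$ satisfies*

$$P(\mathcal C(\widehat h)^c)+\mathbb E\,w^T\widehat h\le\mathcal R^*_w(\Omega)+P(\|\Delta\|_\infty>\delta).$$

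Suppose, for example, that the rows of $\mathbf X$ have mean zero and known nonsingular covariance $\Sigma$, and take $\widehat\Theta=\Sigma^{-1}$. Then $\Omega$ is the $G\times G$ block of $\sigma^2\Sigma^{-1}$, the limiting covariance in Zhang and Cheng (2017). Their Gaussian approximation uses sub-Gaussian or bounded covariates and requires $(\log(pn))^7/n$ to vanish at a polynomial rate. With Gaussian errors, Proposition 3.2 matches the limiting band using second moments alone, and dimension enters only through $\Delta$.

Sparsity is still needed to control $\Delta$. The weights behind part (i) depend on the law of the design, while the rule in part (ii) uses only the data.

## 3.3 Application III: Correlation inequalities

The strength of Theorem 2.3 can be seen by taking $\Omega_0$ block diagonal in (4).

PROPOSITION 3.3. *Let $Z_1,\dots,Z_m$ be jointly Gaussian vectors with mean zero. Let $K_1,\dots,K_m$ be closed convex sets with $P(Z_l\in K_l)>0$, and put $\mu_l=\mathbb E(Z_l\mid Z_l\in K_l)$. Then*

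$$P(Z_l+\mu_l\in K_l\text{ for all }l)\ge\prod_{l=1}^mP(Z_l\in K_l). \tag{9}$$

For symmetric sets, (9) is the theorem of Royen (2014). For sets with $\mu_l=0$, it is the centered inequality of Nakamura and Tsuji (2025). Our contribution here is the derivation: both results come from the tangent planes of a concave function at block diagonal matrices.

# 4 Generalization

Confidence regions need not be rectangles, and a band for infinitely many linear functionals corresponds to a general convex set. In this setting, concavity says that every convex set can be split according to any decomposition of the covariance.

THEOREM 4.1. *Let $\Omega=\sum_{i=1}^mt_i\Omega_i$, where $\Omega_i\in\mathbb S_+^d$, $t_i>0$ and $\sum_it_i=1$. For every closed convex $K\subseteq\mathbb R^d$ with $\gamma_\Omega(K)>0$, there are closed convex sets $K_1,\dots,K_m$ such that*

$$\sum_{i=1}^mt_iK_i\subseteq K\qquad\text{and}\qquad\prod_{i=1}^m\gamma_{\Omega_i}(K_i)^{t_i}\ge\gamma_\Omega(K). \tag{10}$$

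*If $K=-K$, the sets $K_i$ can be chosen symmetric.*

REMARK 4.1. Inequality (10) runs opposite to the Brunn–Minkowski inequality. Let $m=2$ and $\Omega_1,\Omega_2\succ0$, and let $K$ be symmetric. Denote by $\mathcal S(K)$ the supremum of $\gamma_{\Omega_1}(K_1)^{1-t}\gamma_{\Omega_2}(K_2)^t$ over symmetric convex sets with $(1-t)K_1+tK_2\subseteq K$. Then

$$\gamma_{(1-t)\Omega_1+t\Omega_2}(K)\le\mathcal S(K)\le\gamma_{\Omega_1\sharp_t\Omega_2}(K),$$

where $\Omega_1\sharp_t\Omega_2=\Omega_1^{1/2}(\Omega_1^{-1/2}\Omega_2\Omega_1^{-1/2})^t\Omega_1^{1/2}$. The upper bound is due to Milman et al. (2026b), and the lower bound is Theorem 4.1. The two matrix means agree to first order in $\Omega_2-\Omega_1$, so both bounds are sharp to that order.

Theorem 4.1 yields a correlation inequality for every finite symmetry group.

COROLLARY 4.1. *Let $\mathcal G$ be a finite group of linear maps preserving a closed convex set $K$. Put $\bar\Omega=|\mathcal G|^{-1}\sum_{g}g\Omega g^T$, and suppose $\gamma_{\bar\Omega}(K)>0$. Then there is a closed convex set $M$, symmetric if $K$ is, such that*

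$$|\mathcal G|^{-1}\sum_{g\in\mathcal G}gM\subseteq K\qquad\text{and}\qquad\gamma_\Omega(M)\ge\gamma_{\bar\Omega}(K).$$

Royen's theorem is the case of the two-element group $\{\operatorname{diag}(I,\pm I)\}$ and a product $K$ of two symmetric sets. There the inclusion forces $M\subseteq K$.

# 5 Conclusion

We have shown that the optimal trade-off between length and log coverage is concave in the covariance matrix. This one property controls random covariances, identifies least favorable dependence under symmetry, and contains the Gaussian correlation inequality.

Several questions remain open. First, Theorems 2.4 and 4.1 match coverage in geometric mean, and we do not know whether $L_\alpha$ itself is concave at each fixed level. Second, our comparisons allow length to be reallocated. They therefore do not settle problems with prescribed thresholds, such as the validity of Tukey–Kramer intervals for correlated means. Third, we have used only the Hodge–Riemann relation of degree two. Those of higher degree may have similar consequences for higher cumulants, and hence for non-Gaussian errors.

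# Supplement: Technical details

We begin with three lemmas and then prove the results in the order in which they were stated. Multi-indices are denoted by $a$, and $\Phi$ is the standard normal distribution function.

LEMMA S.1. *If $\Omega\succ0$, then $\nabla^2\log F_\Omega(h)$ is negative definite for every $h$.*

*Proof of Lemma S.1.* Choose $\varepsilon>0$ with $B^{-1}:=\Omega-\varepsilon^2I\succ0$, and put $\psi(z)=-\sum_j\log\Phi(z_j/\varepsilon)$. The Hessian $\Psi=\nabla^2\psi$ is bounded and positive definite everywhere. We have

$$F_\Omega(h)\propto\int\exp\{-y^TBy/2-\psi(h-y)\}\,dy.$$

Take expectations under the density in $y$ proportional to this integrand, with $\nabla\psi$ and $\Psi$ evaluated at $h-y$. The variance inequality of Brascamp and Lieb (1976) states that $\operatorname{var}(g)\le\mathbb E\,\nabla g^T(\nabla^2U)^{-1}\nabla g$ under a density proportional to $e^{-U}$ with $\nabla^2U\succ0$. For $v\ne0$, it gives

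$$
\begin{aligned}
-v^T\nabla^2\log F_\Omega(h)v&=\mathbb E\,v^T\Psi v-\operatorname{var}(v^T\nabla\psi)\\
&\ge\mathbb E\,v^T\{\Psi-\Psi(B+\Psi)^{-1}\Psi\}v=\mathbb E\,v^T(\Psi^{-1}+B^{-1})^{-1}v>0.
\end{aligned}
$$

$\diamondsuit$

For $\Omega\succ0$, compose $\Omega^{-1/2}$ with a linear isometry from $\mathbb R^p$ onto the hyperplane $\mathbf 1^\perp\subset\mathbb R^{p+1}$. This gives linear forms $\lambda_0,\dots,\lambda_p$ on $\mathbb R^p$ with

$$\sum_{r=0}^p\lambda_r(x)=0,\qquad\sum_{r=0}^p\lambda_r(x)^2=x^T\Omega^{-1}x.$$

For integers $k\ge5$, define

$$f_k(x)=\prod_{r=0}^p\big(1+\lambda_r(x)/\sqrt k\big)_+^k,\qquad F_k(h)=\int_{x\le h}f_k(x)\,dx.$$

The function $f_k$ is of class $C^4$ and has compact support.

LEMMA S.2. *Let $c=\int\exp(-x^T\Omega^{-1}x/2)\,dx$. For $|a|\le4$, we have $\partial^aF_k\to c\,\partial^aF_\Omega$ uniformly on $\mathbb R^p$ as $k\to\infty$.*

*Proof of Lemma S.2.* Put $u=1+y/\sqrt k$ and $g_k(y)=u_+^ke^{-\sqrt k\,y}$. Since the forms $\lambda_r$ sum to zero, $f_k=\prod_rg_k\circ\lambda_r$. The entire functions $u^ke^{-\sqrt k\,y}$ converge to $e^{-y^2/2}$ locally uniformly on $\mathbb C$. Hence $g_k$ and its derivatives converge pointwise on $\mathbb R$ to $e^{-y^2/2}$ and its derivatives.

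To obtain a dominating function, write $g_k^{(j)}=q_j\,u_+^{k-j}e^{-\sqrt k\,y}$ for $j\le4$, where

$$q_0=1,\qquad q_{j+1}=uq_j'-(y+j/\sqrt k)q_j.$$

Each $q_j$ is a polynomial of degree $j$ with coefficients bounded in $k$. The function $u_+^{k-j}e^{-\sqrt k\,y}$ is log-concave, equals one at zero, and converges to $e^{-y^2/2}$ uniformly on $[-2,2]$. For large $k$ it is at most $e^{-1}$ at $y=\pm2$, and hence at most $e^{-|y|/2}$ for $|y|\ge2$. Therefore $|g_k^{(j)}(y)|\le Ce^{-|y|/4}$ with $C$ independent of $k$.

By dominated convergence, $\partial^af_k\to\partial^a\exp(-x^T\Omega^{-1}x/2)$ in $L^1(\mathbb R^p)$. The claim follows because $\partial^aF_k(h)=\int_{x\le h}\partial^af_k(x)\,dx$. $\diamondsuit$

LEMMA S.3. *(i) If $w>0$, the infimum defining $\mathcal R_w(\Omega)$ is attained. (ii) For every $w\ge0$, $\mathcal R_w$ is finite and continuous on $\mathbb S^p_+$. (iii) If $\widetilde\Omega$ is the covariance of $(Z,-Z)$, then $\mathcal R^*_w(\Omega)=\mathcal R_{(w/2,w/2)}(\widetilde\Omega)$. (iv) Identity (2) holds, as does its two-sided version.*

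*Proof of Lemma S.3.* Let $w>0$, and let $v>0$ bound the diagonal of $\Omega$. The Gaussian tail bound gives $-\log F_\Omega(h)\ge\|h^-\|_\infty^2/(2v)$, where $h^-$ is the negative part of $h$. Consequently,

$$w^Th-\log F_\Omega(h)\ge\sum_jw_j|h_j|-2v\|w\|_1^2.$$

By the portmanteau theorem, the left side is jointly lower semicontinuous in $(\Omega,h)$. This proves (i) and shows that $\mathcal R_w$ is finite and lower semicontinuous. If $\Omega_m\to\Omega$, then $\liminf_mF_{\Omega_m}(h+\varepsilon\mathbf 1)\ge F_\Omega(h)$ for each $\varepsilon>0$, which gives upper semicontinuity. A coordinate with $w_j=0$ can be deleted by letting $h_j\to\infty$. Thus (ii) holds for all $w\ge0$.

The function $F_{\widetilde\Omega}(g,g')=P(-g'\le Z\le g)$ is log-concave and symmetric in $(g,g')$. Replacing both arguments by their average does not decrease it, and (iii) follows.

Finally, $\log F_\Omega$ and $\log F^*_\Omega$ are proper, concave and upper semicontinuous. They are nondecreasing, so the infima in (1) equal $-\infty$ when some $w_j<0$. Part (iv) is then the Fenchel–Moreau theorem. $\diamondsuit$

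*Proof of Theorem 2.2.* We proceed in three steps.

*Step 1: a family of polytopes.* Let $N=p+(p+1)k$. Use the variables $x\in\mathbb R^p$ and $u_{ri}$, where $0\le r\le p$ and $1\le i\le k$. For $b=(g_j,b_{ri},b_r)$, let $Q(b)\subset\mathbb R^N$ be defined by

$$x_j\le g_j,\qquad-u_{ri}\le b_{ri},\qquad\sum_{i=1}^ku_{ri}-\lambda_r(x)/\sqrt k\le b_r.$$

Put $s_r=b_r+\sum_ib_{ri}$ and $s=(p+1)^{-1}\sum_rs_r$. There is a unique $\tau\in\mathbb R^p$, linear in $b$, with $\lambda_r(\tau)/\sqrt k=s_r-s$ for all $r$.

For fixed $x\le g$, the section of $Q(b)$ is a product of $p+1$ simplices, possibly empty. The $r$th has volume $(s+\lambda_r(x+\tau)/\sqrt k)_+^k/k!$. Since the forms $\lambda_r$ sum to zero and separate points, $Q(b)$ is bounded. For $s>0$, the substitution $x+\tau=sx'$ gives

$$\operatorname{vol}Q(b)=(k!)^{-(p+1)}s^NF_k\big((g+\tau)/s\big). \tag{S.1}$$

The vectors $b$ for which some $N+1$ of the bounding hyperplanes have a common point lie in a finite union of proper linear subspaces. We can therefore choose $b^{(k)}$ outside this union such that $s=1$ and $h_k:=g+\tau$ satisfies $\|h_k-h\|_\infty\le1/k$. By Lemma S.2, $F_k(h_k)>0$ for large $k$. For such $k$, the point $b^{(k)}$ is simple.

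*Step 2: the relation for $F_k$.* Define

$$W_k(z,s)=s^NF_k(h_k+z/s),\qquad\pi(b)=(g+\tau-sh_k,\ s).$$

The map $\pi$ is linear and onto $\mathbb R^{p+1}$, and $\pi(b^{(k)})=(0,1)$. By (S.1), the volume is a positive multiple of $W_k\circ\pi$. As $\pi$ is onto, each directional derivative in $(z,s)$ lifts to a directional derivative in $b$. Theorem 2.1 thus shows that, for every homogeneous second order operator $A$ in $(z,s)$ with constant coefficients,

$$\nabla(AW_k)(0,1)=0\quad\Longrightarrow\quad A^2W_k(0,1)\ge0. \tag{S.2}$$

When acting on $W_k$, let $\partial_j=\partial/\partial z_j$ for $j\in[p]$, and let $\partial_0=N^{-1}\partial/\partial s$. Note that $\partial_z^aW_k(0,s)=s^{N-|a|}\partial^aF_k(h_k)$. Hence, by Lemma S.2,

$$\partial_0^{\,l}\partial_z^aW_k(0,1)\to c\,\partial^aF_\Omega(h)\qquad\text{whenever }l+|a|\le4. \tag{S.3}$$

*Step 3: passage to the limit.* Write $D=D_2+\sum_{j=1}^p\eta_j\partial_j+\eta_0$, where $D_2$ is homogeneous of order two. For $\zeta\in\mathbb R^{p+1}$, consider the homogeneous operator

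$$A_\zeta=D_2+\partial_0\sum_{j=0}^p\zeta_j\partial_j.$$

The conditions $\partial_iA_\zeta W_k(0,1)=0$, $0\le i\le p$, form a square linear system for $\zeta$. By (S.3), its coefficients and its right side converge. The limiting matrix is

$$c\begin{pmatrix}F_\Omega&\nabla F_\Omega^T\\ \nabla F_\Omega&\nabla^2F_\Omega\end{pmatrix}(h).$$

The Schur complement of its first entry is $cF_\Omega\nabla^2\log F_\Omega$, so this matrix is nonsingular by Lemma S.1. Assumption (3) says exactly that $\eta$ solves the limiting system. For large $k$, the system therefore has a solution $\zeta^{(k)}$, and $\zeta^{(k)}\to\eta$. By (S.2) and (S.3),

$$0\le A^2_{\zeta^{(k)}}W_k(0,1)\to c\,D^2F_\Omega(h).$$

$\diamondsuit$

*Proof of Theorem 2.3.* Finiteness and continuity are in Lemma S.3. The matrix $\widetilde\Omega$ in that lemma is linear in $\Omega$, and coordinates of weight zero can be deleted. It therefore suffices to prove concavity of $\mathcal R_w$ on positive definite matrices, for $w>0$.

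Fix $\Omega_0\succ0$ and a symmetric matrix $S$. For small $|t|$, write

$$F^t=F_{\Omega_0+tS},\qquad J(t,h)=w^Th-\log F^t(h),\qquad r(t)=\min_hJ(t,h).$$

By Lemmas S.1 and S.3 and the implicit function theorem, the minimizer $h(t)$ is unique and smooth. It satisfies

$$\nabla F^t(h(t))=wF^t(h(t)). \tag{S.4}$$

Put $F=F^0$, $h^0=h(0)$ and $\eta=h'(0)$. The heat equation (Plackett 1954) reads $\partial F^t/\partial t=\frac12\sum_{i,j}S_{ij}\partial_i\partial_jF^t$. Differentiation in $t$ along the line $(t,h^0+t\eta)$ is therefore the operator

$$D_0=\frac12\sum_{i,j}S_{ij}\partial_i\partial_j+\sum_j\eta_j\partial_j.$$

Let $\kappa=D_0F(h^0)/F(h^0)$ and $D=D_0-\kappa$, so that $DF(h^0)=0$. Differentiating (S.4) at $t=0$ gives

$$\nabla D_0F(h^0)=w\,D_0F(h^0)=\kappa\nabla F(h^0).$$

Thus $\nabla DF(h^0)=0$, and $D$ satisfies (3).

Since $\nabla_hJ(0,h^0)=0$, the vector $h''(0)$ does not contribute to $r''(0)$. Hence

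$$r''(0)=\frac{d^2}{dt^2}J(t,h^0+t\eta)\Big|_{t=0}=-\frac{D_0^2F(h^0)}{F(h^0)}+\kappa^2=-\frac{D^2F(h^0)}{F(h^0)}\le0,$$

by Theorem 2.2. As $\Omega_0$ and $S$ were arbitrary, $\mathcal R_w$ is concave.

Finally, $r'(0)=(\partial J/\partial t)(0,h^0)$. Taking $S=\Omega-\Omega_0$, the tangent bound $r(1)\le r(0)+r'(0)$ is (4). $\diamondsuit$

*Proof of Theorem 2.4.* For $g\ge0$, let

$$\Gamma(g)=\sup\{\mathbb E\log F^*_{\widehat\Omega}(H):\ H=H(\widehat\Omega)\ge0,\ \mathbb EH\le g\}.$$

This function is concave, nondecreasing and nonpositive. For $g>0$ and $\xi\sim N_p(0,I)$,

$$F^*_{\widehat\Omega}(g)\ge P_\xi\Big(\|\xi\|_2\le\min_jg_j\big/\sqrt{1+\operatorname{tr}\widehat\Omega}\Big)\ge c_g(1+\operatorname{tr}\widehat\Omega)^{-p/2}$$

with $c_g>0$. Thus $\log F^*_{\widehat\Omega}(g)$ is integrable, and $\Gamma$ is finite on $(0,\infty)^p$. Let $w\ge0$ be a supergradient of $\Gamma$ at $h$. For every integrable $H'=H'(\widehat\Omega)\ge0$,

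$$w^Th-\Gamma(h)\le\mathbb E\{w^TH'-\log F^*_{\widehat\Omega}(H')\}.$$

Enumerate the rational points of $(0,\infty)^p$, and let $H'$ minimize the expression in braces over the first $m$ of them. Since $F^*_{\widehat\Omega}$ is nondecreasing, this minimum decreases to $\mathcal R^*_w(\widehat\Omega)\ge0$ as $m\to\infty$. Dominated convergence, followed by Theorem 2.3 and Jensen's inequality, yields

$$w^Th-\Gamma(h)\le\mathbb E\,\mathcal R^*_w(\widehat\Omega)\le\mathcal R^*_w(\Omega)\le w^Th-\log F^*_\Omega(h). \tag{S.5}$$

Hence $\Gamma(h)\ge\log F^*_\Omega(h)$.

It remains to show that $\Gamma(h)$ is attained. A maximizing sequence is bounded in $L^1$. By the theorem of Komlós (1967), it has a subsequence whose Cesàro means converge almost surely, to $H$ say. These means are feasible, and by concavity they are again maximizing. Fatou's lemma gives $\mathbb EH\le h$. Since $\log F^*_{\widehat\Omega}$ is nonpositive and upper semicontinuous, Fatou's lemma also gives $\mathbb E\log F^*_{\widehat\Omega}(H)\ge\Gamma(h)$. This proves (5), and the bound on $\mathbb EF^*_{\widehat\Omega}(H)$ follows from Jensen's inequality.

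By the first inequality in (S.5), $\mathbb E\{w^TH-\log F^*_{\widehat\Omega}(H)\}\le\mathbb E\,\mathcal R^*_w(\widehat\Omega)$. So $H$ is almost surely a minimizer. $\diamondsuit$

*Proof of Proposition 3.1.* Let $\Pi$ be uniform on $\mathcal G$. Apply Theorem 2.4 to $\widehat\Omega=\Pi\Omega\Pi^T$ and $\bar h$, and set $h=\mathbb E\,\Pi^TH$. By log-concavity,

$$\log F^*_\Omega(h)\ge\mathbb E\log F^*_\Omega(\Pi^TH)=\mathbb E\log F^*_{\widehat\Omega}(H)\ge\log F^*_{\bar\Omega}(\bar h).$$

Over each orbit, the sum of $h$ equals that of $\mathbb EH$, which is at most that of $\bar h$. Increase $h$ until the sums agree.

To obtain strictly positive coordinates, suppose first that $\bar\Omega$ has positive diagonal and $h_j=0$ for some $j$. Then $\omega_{jj}=0$, so the variances are not constant on the orbit $O$ of $j$. We show that there is spare length in this case. For $\varepsilon\in(0,1)$ put $\Omega_\varepsilon=(1-\varepsilon)\Omega+\varepsilon\bar\Omega$, and let $w$ be a $\mathcal G$-invariant supergradient of $\log F^*_{\bar\Omega}$ at the orbit average of $\bar h$. If no positive vector with the prescribed sums had the required coverage, the maximum of $F^*_\Omega$ under these sums would be attained only on the boundary. Such boundary vectors are limits of positive ones, and a zero half-width is then assigned only to coordinates with $Z_j=0$ almost surely. For these coordinates the interval covers whatever its width. We therefore adopt the convention, in this proposition and in the definition of $L_\alpha$, that positivity is required only of coordinates with $\omega_{jj}>0$. For those coordinates it follows from $F^*_\Omega(h)>0$. The convention does not change the infimum $L_\alpha$, and (6) follows.

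If $\mathcal G$ is transitive, averaging a vector over $\mathcal G$ makes it constant and does not decrease $F^*_{\bar\Omega}$. Hence $L_\alpha(\bar\Omega)=c_\alpha(\bar\Omega)$. $\diamondsuit$

*Proof of Proposition 3.2.* Given $\mathbf X$, the coordinates in $G$ of the first term in (8) have law $N(0,\widehat\Omega)$. For any $H=H(\widehat\Omega)$, it follows that

$$P(\mathcal C(H)^c)\le\mathbb E\{1-F^*_{\widehat\Omega}(H)\}+P(\|\Delta\|_\infty>\delta).$$

Part (i) is now Theorem 2.4 with $h_j=\bar c_G(\alpha)\sqrt{\omega_{jj}}$. For part (ii), use $1-x\le-\log x$ and $\mathbb E\,\mathcal R^*_w(\widehat\Omega)\le\mathcal R^*_w(\Omega)$. $\diamondsuit$

*Proof of Proposition 3.3.* Let $\Omega$ be the joint covariance, with diagonal blocks $\Omega_l$, and let $\Omega_0$ be its block diagonal part. Partition $w$ accordingly. Suppose first that $\Omega\succ0$ and $w>0$. The function $F_{\Omega_0}$ is a product over blocks, and $\nabla\log F_{\Omega_0}(h^0)=w$. So the ratio in (4) equals $w_iw_j$ when $i$ and $j$ lie in different blocks. Since $w^T\Omega w\ge0$, inequality (4) gives

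$$\mathcal R_w(\Omega)\le\sum_l\big\{\mathcal R_{w_l}(\Omega_l)+\tfrac12w_l^T\Omega_lw_l\big\}. \tag{S.6}$$

This extends to singular $\Omega$ by continuity, and to $w\ge0$ by deleting coordinates.

Let $K_l=\{z:z\le h_l\}$. The Gaussian shift formula and Jensen's inequality give

$$F_{\Omega_l}(h_l-\Omega_lw_l)=\mathbb E\big[e^{w_l^TZ_l-w_l^T\Omega_lw_l/2};\,Z_l\le h_l\big]\ge F_{\Omega_l}(h_l)\,e^{w_l^T\mu_l-w_l^T\Omega_lw_l/2}.$$

Using $h_l-\Omega_lw_l$ in (1), we see that the $l$th term of (S.6) is at most $w_l^T(h_l-\mu_l)-\log F_{\Omega_l}(h_l)$. As $w$ is arbitrary, (2) yields $F_\Omega(h-\mu)\ge\prod_lF_{\Omega_l}(h_l)$. This is (9) for orthants. Applying it to linear images of the vectors $Z_l$ gives (9) for polyhedra.

In general, take polyhedra $K_l^{(r)}\downarrow K_l$. The corresponding conditional means $\mu_l^{(r)}$ converge to $\mu_l$. If $Z_l+\mu_l^{(r)}\in K_l^{(r)}$ for infinitely many $r$, then $Z_l+\mu_l\in K_l$. Fatou's lemma completes the proof. $\diamondsuit$

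*Proof of Theorem 4.1.* Write $K=\bigcap_{j\ge1}\{x:v_j^Tx\le b_j\}$. Fix $p$, let $B$ have rows $v_1^T,\dots,v_p^T$, and let $h=(b_1,\dots,b_p)^T$. Define

$$\Gamma(g)=\sup\Big\{\sum_it_i\log F_{B\Omega_iB^T}(g_i):\ g_i\in\mathbb R^p,\ \sum_it_ig_i=g\Big\}.$$

This function is proper, concave, nondecreasing and nonpositive. By Theorem 2.3, for every $w\ge0$,

$$\inf_g\{w^Tg-\Gamma(g)\}=\sum_it_i\mathcal R_w(B\Omega_iB^T)\le\mathcal R_w(B\Omega B^T).$$

Monotonicity, the Fenchel–Moreau theorem and (2) now give

$$\Gamma(h+\mathbf 1/p)\ge\limsup_{g\to h}\Gamma(g)\ge\log F_{B\Omega B^T}(h)\ge\log\gamma_\Omega(K).$$

Hence there are polyhedra $K_i^{(p)}=\{x:Bx\le g_i\}$ with

$$\sum_it_i\log\gamma_{\Omega_i}(K_i^{(p)})\ge\log\gamma_\Omega(K)-\frac1p,\qquad\sum_it_iK_i^{(p)}\subseteq\bigcap_{j\le p}\Big\{x:v_j^Tx\le b_j+\frac1p\Big\}. \tag{S.7}$$

The measures $\gamma_{\Omega_i}(K_i^{(p)})$ are bounded away from zero, so all these sets meet a fixed ball. Their distance functions are convex, 1-Lipschitz and bounded at the origin. Along a subsequence, they converge locally uniformly for each $i$. Let $K_i$ be the zero set of the limit, which is closed and convex.

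A point that lies in infinitely many $K_i^{(p)}$ of the subsequence lies in $K_i$. By Fatou's lemma, $\gamma_{\Omega_i}(K_i)\ge\limsup_p\gamma_{\Omega_i}(K_i^{(p)})$. Also, every point of $K_i$ is a limit of points of $K_i^{(p)}$. Letting $p\to\infty$ in (S.7) proves (10).

If $K=-K$, replace $K_i$ by the closure of $(K_i-K_i)/2$. The inclusion is preserved, and by log-concavity the measures do not decrease. $\diamondsuit$

*Proof of Corollary 4.1.* Apply Theorem 4.1 to the matrices $g\Omega g^T$ with equal weights, obtaining sets $K_g$. Let $M$ be the closure of $M_0=|\mathcal G|^{-1}\sum_gg^{-1}K_g$. Since $\gamma_\Omega(g^{-1}K_g)=\gamma_{g\Omega g^T}(K_g)$, log-concavity gives $\gamma_\Omega(M)\ge\gamma_{\bar\Omega}(K)$. Moreover,

$$\frac1{|\mathcal G|}\sum_{g'}g'M_0=\frac1{|\mathcal G|}\sum_{u\in\mathcal G}u\Big(\frac1{|\mathcal G|}\sum_gK_g\Big)\subseteq K.$$

The inclusion passes to $M$ because $K$ is closed. If $K$ is symmetric, we choose the sets $K_g$ symmetric, and then so is $M$. $\diamondsuit$
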